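\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\def\R{\mathbb R}\def\C{\mathbb C}
\def\Op{\operatorname{Op}}\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\la{\langle}\def\ra{\rangle}\def\eps{\varepsilon}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cT{\mathcal T}
\def\cU{\mathcal U}\def\cV{\mathcal V}

\title{Quasilinear Schr\"odinger systems with chaotic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that general quasilinear Schr\"odinger systems in $\R^n$ can be locally well-posed for large smooth data which violate the non-trapping condition. The initial metric may have a fractal hyperbolic trapped set, provided that a topological pressure is negative. This pressure weighs the amplification due to the first order terms against the instability of the geodesics.
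\end{abstract}

\maketitle

\section{Introduction and main result}

Let $n\ge2$ and $d\ge1$. This paper concerns the Cauchy problem
\begin{equation}\label{CP}
\begin{cases}
i\partial_tu+g^{jk}(u,\nabla u)\partial_j\partial_ku=F(u,\nabla u),&(t,x)\in[0,T]\times\R^n,\\
u(0,x)=u_0(x),&x\in\R^n,
\end{cases}
\end{equation}
for a $\C^d$-valued unknown $u$; repeated indices are summed. The real symmetric matrix $g$ and the function $F$ are smooth in the real sense, so they may depend on $\bar u$ and $\nabla\bar u$. We assume $g(0)=I$, $F(0)=0$, $dF(0)=0$, and no other structure. We fix $\kappa\in(1,2]$ and take the data in
\[
\cH=\{u:\ \la x\ra^\kappa u\in H^\infty(\R^n)\},\qquad \la x\ra=\sqrt{1+|x|^2}.
\]

The linearization of \eqref{CP} at a function $u$ has the form
\begin{equation}\label{L}
Lv=i\partial_tv+\partial_j(g^{jk}\partial_kv)+b^j\partial_jv+\tilde b^j\partial_j\bar v+cv+\tilde c\bar v,
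\end{equation}
where $b^j,\tilde b^j,c,\tilde c$ are $d\times d$ matrices depending on $u,\nabla u,\nabla^2u$. Let $g_0,b_0$ be the coefficients $g,b$ computed from $u_0$. We always suppose that $g_0$ is positive definite. Let $\Phi^\tau$ be the Hamilton flow of $p_0(x,\xi)=g_0^{jk}(x)\xi_j\xi_k$, that is, the geodesic flow. The \emph{trapped set} is the compact set
\[
K=\{z=(x,\xi):\ p_0(z)=1,\ \{\Phi^\tau z\}_{\tau\in\R}\text{ is bounded}\}.
\]
Along a geodesic, high frequency waves are amplified by the matrix $\cA_\tau$ defined by
\[
\partial_\tau\cA_\tau(z)=-(b_0\cdot\xi)(\Phi^\tau z)\,\cA_\tau(z),\qquad \cA_0=I.
\]

For scalar equations with time independent coefficients and $\tilde b=\tilde c=0$, Ichinose \cite{Ic} proved that $L^2$ well-posedness forces $\log|\cA_\tau(z)|$ to be bounded on $\R\times\{p_0=1\}$. This extends the Takeuchi--Mizohata condition. The decay of the data controls $\cA_\tau$ near infinity, but a closed geodesic will in general make it grow exponentially. For this reason the large data theory of \eqref{CP}, which goes back to Kenig, Ponce, Rolvung and Vega \cite{KPV,KPRV}, assumes that $K$ is empty. A recent form of it is due to Marzuola, Metcalfe and Tataru \cite{MMT}; here $l^1H^s$ is a Sobolev space with summability over cubes.

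\begin{Th}[\cite{MMT}]
Let $g$ be uniformly elliptic, $s>\frac n2+3$ and $u_0\in l^1H^s$. If $K=\emptyset$, then \eqref{CP} is locally well-posed in $l^1H^s$.
\end{Th}

Pineau and Taylor \cite{PT} removed the ellipticity assumption and kept the non-trapping one. Trapping is harmless for equations whose structure gives a direct energy estimate (see \cite{Po,FI}), and it has been treated for nonlinearities without derivatives (see \cite{Chr}). For the general equation \eqref{CP} we have found no well-posedness theorem in the literature that allows trapped geodesics. Our purpose is to prove one.

\begin{Rem}
In $\R^n$ one cannot restrict attention to simple trapped sets. The flows of the metrics $\theta g_0+(1-\theta)I$, $0\le\theta\le1$, have a common isolating neighbourhood $\{|x|\le R\}$. Hence the Conley index \cite{Co} of $K$ is trivial. A non-empty $K$ is therefore never a finite union of hyperbolic closed orbits, or of compact normally hyperbolic manifolds, since the index of such a set has non-zero homology modulo $2$. We shall not use this fact, but it explains why we work with fractal sets.
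\end{Rem}

Recall that $K$ is \emph{hyperbolic} if the tangent bundle of $\{p_0=1\}$ has over $K$ a continuous invariant splitting $\R H_{p_0}\oplus E^u\oplus E^s$ such that
\[
\|d\Phi^{\tau}|_{E^s}\|+\|d\Phi^{-\tau}|_{E^u}\|\le Ce^{-c\tau},\qquad\tau\ge0.
\]
Both bundles then have dimension $n-1$. Put $J_\tau=|\det d\Phi^\tau|_{E^u}|$. A set $S\subset K$ is $(\tau,\eps)$-separated if the orbits of any two of its points are at least $\eps$ apart at some time in $[0,\tau]$. Taking the supremum over such sets, we define the \emph{pressure} $\cP$ by
\begin{equation}\label{pressure}
Z(\tau,\eps)=\sup_S\sum_{z\in S}\frac{\|\cA_\tau(z)\|}{J_\tau(z)^{1/2}},\qquad
\cP=\lim_{\eps\to0}\limsup_{\tau\to+\infty}\frac1\tau\log Z(\tau,\eps).
\end{equation}
The empty set counts as hyperbolic, with $\cP=-\infty$. Our main result is the following.

\begin{Th}\label{main}
Let $u_0\in\cH$ be such that $g_0$ is positive definite, $K$ is hyperbolic and $\cP<0$. Then there are $T^*>0$ and a neighbourhood of $u_0$ in $\cH$ such that, for every datum in this neighbourhood, \eqref{CP} has a unique solution in $C([0,T^*];\cH)$. The map from the datum to the solution is smooth tame.
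\end{Th}

Theorem \ref{bumps} shows that the hypothesis is met, for every $F$, by sums of arbitrarily large non-trapping bumps placed far apart in general position. The trapped set may then have positive entropy, and Ichinose's condition may fail (Example \ref{ex}). The price is a loss of derivatives in the linear estimates. This loss is unavoidable, and some bound on the amplification is needed to keep it fixed (Proposition \ref{loss}). We do not claim that $\cP<0$ is necessary, and we do not aim at low regularity.

The strategy is the one that Ascanelli and Boiti \cite{AB} used for semilinear $p$-evolution equations on the line. They conjugate the linearized operator by $e^\Lambda$, where $\Lambda$ has size $\log\la\xi\ra$ and is monotone along the rays. They accept the resulting loss of derivatives, and recover it with the Nash--Moser theorem. Such weights go back to \cite{KB}, and ours is built on an escape function of Doi's type \cite{Do}.

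No weight can be strictly monotone along a closed geodesic. We therefore let $\Lambda$ work outside a ball, and use it to make the incoming waves much smoother than the waves in the ball. The latter are then estimated by the former through the pressure condition. This arrangement is related to the gluing method of \cite{DV}. Hintz and Vasy \cite{HV} used a Nash--Moser scheme to overcome trapping for wave equations.

Pressure conditions were introduced in scattering theory by Ikawa \cite{Ik}. The closest results are those of Nonnenmacher and Zworski \cite{NZ} and, with a damping term, of Schenck \cite{Sc}; see also \cite{An}. They concern a fixed operator, whereas here the metric moves with the solution and the estimates must be tame. We give a different proof, based on a contraction property over one step of fixed length, which is stable under perturbations. It combines wave packets, as in \cite{FT}, with a norm defined by integration over expanding plaques, as in \cite{DL}.

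Section \ref{sec2} treats the linearized problem and Section \ref{sec3} proves Theorem \ref{main}. Section \ref{sec4} contains the examples and the lower bound for the loss. The appendices state the standard tools.

\section{The linearized problem}\label{sec2}

Here $g_0,b_0$ are any coefficients such that $g_0$ is real, symmetric and positive definite, and $\la x\ra^\kappa(g_0-I)$, $\la x\ra^\kappa b_0$ belong to $C_b^\infty$, the space of functions with all derivatives bounded. We set
\[
\nu=4n+6,\qquad\sigma=4\nu+2,\qquad r=10(\sigma+3),\qquad\delta=1/10.
\]
Let $L$ be of the form \eqref{L} on $[0,T]$, $T\le1$, with $g$ real and symmetric. Suppose that $\la x\ra^\kappa a\in C^r([0,T];C_b^\infty)$ for every entry $a$ of $g-I,b,\tilde b,c,\tilde c$, and put
\[
|L|_k=\max_a\ \max_{l\le r,\,|\beta|\le k}\ \sup_{t,x}\ \la x\ra^\kappa|\partial_t^l\partial_x^\beta a|.
\]
We write $\|\cdot\|_s$ for the norm of $H^s$.

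\begin{Th}\label{lin}
Let $K$ be hyperbolic and $\cP<0$. For every $C_*>0$ there is $\eta>0$ with the following property. If
\begin{equation}\label{adm}
|L|_{r+2}<C_*,\qquad\sup_t\big(\|g(t)-g_0\|_{C^2}+\|b(t)-b_0\|_{L^\infty}\big)<\eta,
\end{equation}
then for all $v_0\in H^\infty$ and $f\in C([0,T];H^\infty)$ the problem $Lv=f$, $v(0)=v_0$ has a unique solution $v\in C^1([0,T];H^\infty)$. For all integers $s\ge2$,
\begin{equation}\label{tame}
\|v(t)\|_s\le C_s\big(I_{s+\sigma}+|L|_{s+\sigma+2}\,I_{2+\sigma}\big),\qquad I_k=\|v_0\|_k+\int_0^T\|f\|_k\,dt.
\end{equation}
\end{Th}

Unless otherwise stated, constants depend only on $g_0,b_0,C_*,\kappa$ and on the Sobolev and symbol indices. The number $\eta$ will be decreased finitely many times, never in a way that depends on $s$. The Weyl quantization $\Op$, the symbol classes $S^m$ and $\cD^m=\la x\ra^{-\kappa}S^m$, and the wave packets $\phi_z=\cT_z\varphi_0$ are described in Appendix \ref{appB}. We put $p=g^{jk}(t,x)\xi_j\xi_k$ and $\Psi^\tau=\Phi^{-\tau}$.

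We begin with an escape function. For $R\ge1$ and $\xi\ne0$ let
\[
\la x\ra_R=\sqrt{R^2+|x|^2},\qquad\gamma=\frac{x\cdot\xi}{\la x\ra_R|\xi|},\qquad q=\Big(2-\Big(\frac R{\la x\ra_R}\Big)^{\kappa-1}\Big)\gamma.
\]
Then $|q|<2$ everywhere, and $|q|\le\sqrt2-\frac12<1$ for $|x|\le R$. We call $z$ \emph{incoming} if $\{\Psi^\tau z\}_{\tau\ge0}$ is unbounded.

\begin{Lemma}\label{esc}
We can fix $R$ so that, for $|x|\ge R/2$,
\begin{equation}\label{mono}
H_pq\ge\la x\ra^{-\kappa}|\xi|,\qquad H_{p_0}q\ge\la x\ra^{-\kappa}|\xi|,\qquad H_{p_0}^2|x|^2\ge|\xi|^2.
\end{equation}
The incoming points form an open set. For every compact set $\cO$ of incoming points there is $\tau>0$ such that $q<-7/4$ on $\Psi^\tau(\cO)$.
\end{Lemma}

\begin{proof}
For $H_0=2\xi\cdot\partial_x$ we have $H_0\la x\ra_R=2|\xi|\gamma$ and $H_0\gamma=2|\xi|(1-\gamma^2)/\la x\ra_R$. Hence
\[
H_0q\ge2(\kappa-1)R^{\kappa-1}\la x\ra_R^{-\kappa}|\xi|.
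\]
On the other hand $|H_pq-H_0q|\le C\la x\ra^{-\kappa}|\xi|$ with $C$ independent of $R$, and likewise for $p_0$. Also $H_{p_0}^2|x|^2=(8+O(\la x\ra^{1-\kappa}))|\xi|^2$. This gives \eqref{mono} for large $R$.

By convexity, $z$ is incoming if and only if $|x|>R$ and $\partial_\tau|x|^2>0$ at some point of its $\Psi$-orbit. This is an open condition. On such an orbit $|x|\ge c\tau$ for large $\tau$, so $\xi$ has a limit $\xi_\infty\neq0$, $x/\tau\to-2\xi_\infty$ and $q\to-2$. By \eqref{mono} the open sets $\{q\circ\Psi^\tau<-7/4\}$ increase with $\tau$. The last claim follows by compactness.
\end{proof}

To obtain tame estimates we smooth the coefficients, as in \cite{Ta}. Let $1=\sum_{j\ge0}\psi_j(\xi)$ be a radial dyadic partition of unity. Let $\vartheta$ be a real radial cut-off, supported in the unit ball and equal to $1$ near $0$. For a coefficient $a$ put
\[
a_j=\vartheta(2^{-\delta j}D_x)a,\qquad a^\sharp(t,x,\xi)=\sum_ja_j(t,x)\psi_j(\xi).
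\]
For $l,|\beta|\le r$, Taylor's formula gives
\begin{equation}\label{sharp}
\partial_t^l\partial_x^\beta a^\sharp\in\cD^0,\qquad
|\partial_\xi^\alpha\partial_t^l\partial_x^\beta(a^\sharp-a)|\le C_\alpha\la x\ra^{-\kappa}\la\xi\ra^{-|\alpha|-\delta(r-|\beta|)}.
\end{equation}
The point is that \emph{all} the seminorms are bounded in terms of $C_*$. Let $p^\sharp=(g^{jk})^\sharp\xi_j\xi_k$, which is real and even in $\xi$. We shall reduce the problem to an equation
\begin{equation}\label{red}
\partial_tw=\Op(\ell)w+f,\qquad\ell=-ip^\sharp-b^\sharp\cdot\xi+\ell_0,\qquad\ell_0\in\cD^{1/2},
\end{equation}
with $w\in C^1([0,T];H^\infty)$.

Fix $s\in\R$. Our change of unknown is $w\mapsto\cE w$, where
\[
\cE=\Op(e^\Lambda),\qquad\Lambda=(s-\nu q)\,(1-\vartheta(\xi))\log|\xi|.
\]
We use the indices $s_+=s+2\nu+1$, $s_-=s-2\nu-3$, $\mu=s+\frac32\nu-1$, and the quantities
\[
\cN=\big(\|\cE w\|_0^2+\|w\|_{s_-}^2\big)^{1/2},\qquad
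\cM(t)=\sup_{[0,t]}\cN+\|w(0)\|_{s_+}+\int_0^t\|f\|_{s_+}.
\]

\begin{Lemma}\label{weight}
{\rm(a)} $\|w\|_{s_-+2}\le C\cN\le C'\|w\|_{s_+}$.

{\rm(b)} If $\beta\in C_0^\infty(\{\xi\ne0,\ q<-3/2\})$, then $\|\Op_h(\beta)w\|_0\le Ch^\mu\cN$ for small $h$.

{\rm(c)} For every $N$ there is $\ell_2\in\cD^1$ such that
\[
\cE\Op(\ell)-\Op(-ip^\sharp+H_{p^\sharp}\Lambda+\ell_2)\,\cE\in\Op S^{-N}.
\]
\end{Lemma}

\begin{proof}
For every $\epsilon>0$ we have $e^\Lambda\in S^{s+2\nu+\epsilon}$, and $e^{-\Lambda}\partial_\xi^\alpha\partial_x^\beta e^\Lambda=O(\la x\ra^{-|\beta|}\la\xi\ra^{\epsilon-|\alpha|})$, with the corresponding bounds for its derivatives. For any symbol $a$, the composition formula reads
\[
a\#e^\Lambda\sim\Big(a+\sum_{k\ge1}T_ka\Big)e^\Lambda,\qquad
e^\Lambda\#a\sim\Big(a+\sum_{k\ge1}(-1)^kT_ka\Big)e^\Lambda.
\]
Here $T_ka$ is a linear combination of the terms $(\partial_x^\alpha\partial_\xi^\beta a)\,e^{-\Lambda}\partial_\xi^\alpha\partial_x^\beta e^\Lambda$ with $|\alpha+\beta|=k$, and $T_1a=\frac1{2i}H_a\Lambda$. Thus $T_k$ lowers the order by $4k/5$ in both scales $S^m$ and $\cD^m$. Inverting $I+\sum T_k$ by a finite Neumann series, we find
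\begin{equation}\label{div}
\Op(ae^\Lambda)-\Op(a+a')\,\cE\in\Op S^{-N},
\end{equation}
where $a'$ is a finite linear combination of terms $T_{k_1}\cdots T_{k_j}a$ with $j\ge1$.

In particular $\|\Op(ae^\Lambda)w\|_0\le C\cN$ for $a\in S^0$. We apply this with $ae^\Lambda=\la\xi\ra^{s_-+2}$ and with $ae^\Lambda=h^{-\mu}\beta(x,h\xi)$. This proves the first inequality in (a), and (b). The second inequality in (a) follows from the order of $e^\Lambda$.

For (c), note that $\ell+i|\xi|^2\in\cD^2$ and $T_k|\xi|^2=0$ for $k\ge3$. Hence, modulo $S^{-N}$, the symbol $e^\Lambda\#\ell-\ell\#e^\Lambda$ equals $ae^\Lambda$ with $a\in H_{p^\sharp}\Lambda+\cD^1$. We have $a-2\xi\cdot\partial_x\Lambda\in\cD^{6/5}$. Every term of $T_k(\xi\cdot\partial_x\Lambda)$ contains at least two $x$-derivatives of $\Lambda$, and so decays like $\la x\ra^{-2}$. Therefore $a'\in\cD^1$ in \eqref{div}, and (c) follows.
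\end{proof}

Next we follow wave packets of frequency $1/h$ over times of order $h$. Set
\[
W(t,z)=\Big|\int w(t,y)\overline{\phi_z(y)}\,dy\Big|,\qquad\cA^-_\tau=\cA_\tau\circ\Psi^\tau,
\]
\[
\Sigma_\tau=\big(I+d\Psi^\tau(d\Psi^\tau)^{T}\big)^{1/2},\qquad\theta_\tau=\|\cA_\tau^-\|\,(\det\Sigma_\tau)^{1/2}.
\]

\begin{Lemma}\label{packet}
Let $\cK\subset\{\xi\ne0\}$ be compact and $\tau>0$. If $\eta$ and $h$ are small, then the following holds for $z\in\cK$.

{\rm(a)} $W(t,z)\le Ch^\mu\cM(t)$, if either $t\le h\tau$, or $q<-7/4$ on $\Psi^\tau(\cK)$.

{\rm(b)} For $t\ge h\tau$ there is a map $\tilde\Psi$ such that, with $\Psi_\zeta z=\tilde\Psi z+\sqrt h\,\Sigma_\tau(z)\zeta$,
\[
W(t,z)\le C_n\theta_\tau(z)\int_{|\zeta|\le h^{-1/4}}W(t-h\tau,\Psi_\zeta z)\frac{d\zeta}{\la\zeta\ra^{2n+1}}+Ch^\mu\cM(t).
\]
The constant $C_n$ depends only on $n$. Uniformly in $L$, $t$ and $|\zeta|\le h^{-1/4}$, we have $\Psi_\zeta\to\Psi^\tau$ in $C^1(\cK)$ as $\eta,h\to0$, and $|p(t,\Psi_\zeta z)-p(t,z)|\le Ch^{1/4}$.
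\end{Lemma}

\begin{proof}
Take $\beta_0\in C_0^\infty(\{\xi\neq0\})$ real and equal to $1$ near $\bigcup_{0\le\varsigma\le\tau}\Psi^\varsigma(\cK)$. For $0\le\varsigma\le\min(\tau,t/h)$ define
\[
\tilde p=\beta_0\,h^2p^\sharp(t-h\varsigma,x,\xi/h),\qquad\tilde a=\beta_0\,h\,(\ell+ip^\sharp)^*(t-h\varsigma,x,\xi/h).
\]
Given a unit vector $e\in\C^d$, let $\phi(\varsigma)$ solve
\[
\partial_\varsigma\phi=\Op_h(ih^{-1}\tilde p+\tilde a)\phi,\qquad\phi(0)=\phi_ze.
\]
Let $z(\varsigma)$ be the integral curve of $-H_{\tilde p}$ starting at $z$, and put $\tilde\Psi z=z(\tau)$. By \eqref{sharp}, $\tilde p=\beta_0\,p(t)+O(h)$ in $C^2$. Together with \eqref{adm}, this gives the last assertions of (b).

Write $\phi=e^{i\alpha(\varsigma)}\cT_{z(\varsigma)}\varphi(\varsigma)$. For a suitable real $\alpha$, the constant and linear terms of $\tilde p$ at $z(\varsigma)$ cancel (see \cite{CR}). We get $\partial_\varsigma\varphi=\Op(G)\varphi$, $\varphi(0)=\varphi_0e$, where
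\[
G(\zeta)=\frac ih\Big(\tilde p(z(\varsigma)+\sqrt h\zeta)-\tilde p(z(\varsigma))-\sqrt h\,\nabla\tilde p(z(\varsigma))\cdot\zeta\Big)+\tilde a(z(\varsigma)+\sqrt h\zeta).
\]
By \eqref{sharp}, the derivatives of $\tilde p$ of order $k$ are $O(h^{-\delta(k-3)_+})$, and those of $\tilde a$ are $O(h^{-\delta k})$. So the first term of $G$ is scalar, purely imaginary, vanishes to second order at $0$, and has bounded derivatives of every order $\ge2$. The second term is bounded with all its derivatives.

Let $Z$ denote any of the operators $y_j,D_{y_j}$. Then $[Z,\Op(G)]=\pm i\Op(\partial G)$, and
\begin{equation}\label{comm}
\|\Op(\partial G)\psi\|_0\le C\max_Z\|Z\psi\|_0+C\|\psi\|_0.
\end{equation}
Apply Gronwall's inequality to the norms $\|Z_1\cdots Z_k\varphi\|_0$. It shows that the evolution of $\Op(G)$ is uniformly bounded on the Schwartz space $\mathcal S$.

Since $\varphi$ is bounded in $\mathcal S$, we have $\|\phi(\varsigma)\|_k\le C_kh^{-k}$ for all real $k$. Moreover $\phi(\varsigma)$ is $O(h^\infty)$ in $\mathcal S$ microlocally outside any fixed neighbourhood of $z(\varsigma)$. In particular $\partial_\varsigma\phi-h\Op(\ell)^*\phi=O(h^\infty)$. Differentiating $\la w(t-h\varsigma),\phi(\varsigma)\ra$ and using \eqref{red}, we obtain
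\begin{equation}\label{dual}
|\la w(t),\phi_ze\ra|\le|\la w(t-h\varsigma),\phi(\varsigma)\ra|+Ch^\mu\cM(t).
\end{equation}
If $t\le h\tau$, we take $\varsigma=t/h$ and get (a). In the other case of (a) we may assume $t>h\tau$. We take $\varsigma=\tau$ and use Lemma \ref{weight}(b), with $\beta=1$ near $\Psi^\tau(\cK)$.

To prove (b), we compare $G$ with
\[
G^0(\zeta)=\tfrac i2\nabla^2p_0(\Psi^\varsigma z)\zeta\cdot\zeta-(b_0\cdot\xi)^*(\Psi^\varsigma z).
\]
As $\eta,h\to0$, the difference $G-G^0$ and each of its derivatives is $o(1)\la\zeta\ra^3$, uniformly. By Duhamel's formula, $\varphi(\tau)-\varphi^0\,(\cA_\tau^-)^*e\to0$ in $\mathcal S$. Here $\varphi^0$ is the evolution of $\varphi_0$ under the quadratic part of $G^0$, whose classical flow at time $\tau$ is $d\Psi^\tau(z)$. By \eqref{gauss}, for small $\eta$ and $h$,
\[
\det\Sigma_\tau\,\Big|\int\varphi(\tau)\,\overline{\varphi_{\Sigma_\tau\zeta}}\,dy\Big|\le C_n\theta_\tau(z)\la\zeta\ra^{-2n-1}.
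\]
Now expand $\varphi(\tau)$ by \eqref{resol}, with integration variable $\Sigma_\tau\zeta$, and insert the result in \eqref{dual} with $\varsigma=\tau$. The region $|\zeta|>h^{-1/4}$ contributes $O(h^\infty)\cM(t)$. Indeed $\varphi(\tau)$ is bounded in $\mathcal S$, and
\begin{equation}\label{crude}
W(t',z')\le C(\la z'\ra/h)^{|s_-|}\cN(t')\qquad\text{for all }t',z'.
\end{equation}
Taking the supremum over $e$ gives (b).
\end{proof}

The pressure condition enters only in the next lemma. On $K$ put $J^-_\tau=|\det d\Psi^\tau|_{E^s}|$. The symplectic form is invariant and pairs $E^s$ with $E^u$ non-degenerately. Hence $J_\tau^-$ and $J_\tau\circ\Psi^\tau$ are comparable, uniformly in $\tau$, and
\begin{equation}\label{sym}
\cP\text{ is unchanged if }(\Phi,\cA,J)\text{ is replaced by }(\Psi,\cA^-,J^-)\text{ in \eqref{pressure}}.
\end{equation}
Let $E^c$ be spanned by $H_{p_0}$ and $\xi\cdot\partial_\xi$. By homogeneity, $d\Psi^\tau$ fixes the first field and maps the second to $\xi\cdot\partial_\xi-\tau H_{p_0}$. Also $\det\Sigma_\tau\le2^n\max_k\|\bigwedge^kd\Psi^\tau\|$. The splitting $\R^{2n}=E^s\oplus E^c\oplus E^u$ therefore gives
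\begin{equation}\label{det}
\det\Sigma_\tau\le C(1+\tau)J_\tau^-\qquad\text{on }K.
\end{equation}

For $y\in K$ let $\pi_y$ be the projection on $E^s(y)$ along $E^c\oplus E^u$. Define the cones
\[
\cC_a(y)=\{X:\ |X-\pi_yX|\le a|\pi_yX|\}.
\]
Choose $\tau_0$ so that $d\Psi^{\tau_0}\cC_2(y)\subset\cC_{1/4}(\Psi^{\tau_0}y)$ for all $y\in K$. Then fix $\eps>0$ so small that the closed $\eps$-neighbourhood $K_\eps$ of $K$ avoids $\{\xi=0\}$ and, for $y,y'\in K$:
\begin{itemize}
\item[(i)] $\cC_1(y')\subset\cC_2(y)$ if $|y-y'|\le2\eps$;
\item[(ii)] $\Psi^{\tau_0}z-\Psi^{\tau_0}z'\in\cC_{1/2}(\Psi^{\tau_0}y)$ if $z,z'\in\bar B(y,\eps)$ and $z-z'\in\cC_2(y)$.
\end{itemize}

A \emph{plaque} based at $y\in K$ is a compact set $D\subset\bar B(y,\eps)$ whose chords $z-z'$ all lie in $\cC_1(y)$. The map $\pi_y$ is injective on $D$, and we let $m_D$ be the pull-back of Lebesgue measure on $E^s(y)$. For a Borel function $U\ge0$ we set
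\[
[U]=\sup_D\int_DU\,dm_D,
\]
where the supremum is over all plaques and base points. Slicing a ball $\bar B(y,\eps)$ by the translates of $E^s(y)$ produces plaques. So, if $U$ vanishes outside a finite union of such balls, Fubini's theorem gives
\begin{equation}\label{fub}
\int U\,dz\le C[U],
\end{equation}
with $C$ depending on the number of balls.

\begin{Lemma}\label{contr}
For every $\eps_*>0$ there are $\tau_*,\eta_*>0$ and a neighbourhood $\cU$ of $K$, contained in finitely many balls $\bar B(y,\eps)$, such that
\[
[\,1_\cU\,\theta_{\tau_*}\,U\circ\Psi'\,]\le\eps_*[U]
\]
for all Borel $U\ge0$ and all maps $\Psi'$ with $\|\Psi'-\Psi^{\tau_*}\|_{C^1(K_\eps)}\le\eta_*$.
\end{Lemma}

\begin{proof}
Let $\tau$ be a multiple of $\tau_0$. In this proof $c$ and $C$ do not depend on $\tau$. Put
\[
\omega=\theta_\tau/J_\tau^-\ \text{ on }K,\qquad\dist_\tau(z,z')=\max_{0\le\varsigma\le\tau}|\Psi^\varsigma z-\Psi^\varsigma z'|.
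\]
Choose $y_1,y_2,\dots$ successively, so that $y_i$ maximizes $\omega$ on the compact set
\[
\{y\in K:\ \dist_\tau(y,y_j)\ge\eps/4\ \text{ for all }j<i\}.
\]
The process stops after finitely many steps. For $y\in K$ let $i(y)$ be the least $i$ with $\dist_\tau(y,y_i)<\eps/4$. Then $\omega(y)\le\omega(y_{i(y)})$. The points $y_i$ are $(\tau,\eps/4)$-separated for $\Psi$. By \eqref{det}, \eqref{sym} and $\cP<0$,
\begin{equation}\label{sum}
\sum_i\omega(y_i)\longrightarrow0\qquad\text{as }\tau\to+\infty.
\end{equation}

Let $\cU$ be a finite union of balls $B(y,\rho)$, $y\in K$, covering $K$. We take $\rho$ so small, depending on $\tau$, that $\theta_\tau\le2\theta_\tau(y)$ and $\dist_\tau(\cdot,y)\le\eps/4$ on $B(y,\rho)$. Let $D$ be a plaque. Split $D\cap\cU$ into disjoint Borel pieces $D_y\subset B(y,\rho)$. Then $D_y\subset D^{i(y)}$, where
\[
D^i=D\cap\{\dist_\tau(\cdot,y_i)\le\eps/2\}.
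\]

By (i), the chords of $D^i$ lie in $\cC_2(y_i)$. Applying (ii) repeatedly, we see that the chords of $\Psi^\tau(D^i)$ lie in $\cC_{1/2}(\Psi^\tau y_i)$. This set is contained in $\bar B(\Psi^\tau y_i,\eps/2)$. If $\eta_*$ is small, depending on $\tau$, it follows that $\Psi'$ is injective on $D$ and that $\hat D^i=\Psi'(D^i)$ is a plaque based at $\Psi^\tau y_i$.

We claim that
\begin{equation}\label{jac}
m_{\hat D^{i(y)}}(\Psi'X)\ge c\,J_\tau^-(y)\,m_D(X)\qquad\text{for Borel }X\subset D_y.
\end{equation}
By (i), the chords of $D_y$ lie in $\cC_2(y)$ and those of $\Psi'(D_y)$ lie in $\cC_2(\Psi^\tau y)$. Hence $\pi_y$ and $\pi_{\Psi^\tau y}$ are uniformly bi-Lipschitz on these two sets. Up to uniform factors, we may use them to compute the two measures in \eqref{jac}. Since the splitting is invariant, the map
\[
\pi_yz\longmapsto\big(d\Psi^\tau(y)|_{E^s}\big)^{-1}\pi_{\Psi^\tau y}\Psi'z,\qquad z\in D_y,
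\]
is the identity plus a map with Lipschitz constant at most $1/2$, if $\rho$ and $\eta_*$ are small. It therefore reduces measure at most by the factor $2^{n-1}$. This proves \eqref{jac}.

The sets $\Psi'(D_y)$ are disjoint, so
\[
\int_{D\cap\cU}\theta_\tau\,U\circ\Psi'\,dm_D\le C\sum_y\omega(y)\int_{\Psi'(D_y)}U\,dm_{\hat D^{i(y)}}\le C\sum_i\omega(y_i)\,[U].
\]
By \eqref{sum}, it suffices to take $\tau_*=\tau$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lin}]
The argument has five steps:
\begin{itemize}
\item[{\bf Step 1.}] reduction to \eqref{red};
\item[{\bf Step 2.}] an energy estimate for $\cE w$, with an error supported in $|x|<R$;
\item[{\bf Step 3.}] a bound for this error in terms of $\cM$;
\item[{\bf Step 4.}] the a priori estimate \eqref{tame};
\item[{\bf Step 5.}] existence of the solution.
\end{itemize}
Steps 1--4 use the first condition in \eqref{adm} only through a bound for $|L|_{r+1}$.

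\smallskip\noindent{\bf Step 1.}
Write $Lv=f$ as $\partial_tv=Av-if$. Then $Av-i\Delta v$ is a sum of terms $a\partial^\alpha v$ with $|\alpha|\le2$ and $a\partial^\alpha\bar v$ with $|\alpha|\le1$. Let $A^\sharp$ be obtained by replacing each $a$ with $\sum_ja_j\psi_j(D)$. Passing to Weyl symbols and using \eqref{sharp}, we find
\[
A^\sharp v=\Op(\ell_1)v+\Op(\tilde\ell)\bar v,
\]
where $\tilde\ell\in\cD^1$ and $\ell_1$ has the form required in \eqref{red}. Indeed, the first order term produced by the change of quantization cancels the one coming from $(\partial_jg^{jk})\partial_k$. The first $r$ time derivatives of $\tilde\ell$ and $\ell_1+ip^\sharp$ are bounded in $\cD^1$.

We remove $\bar v$ by the diagonalization of \cite{Ch,KPV}, carried to high order. Put $\check a(x,\xi)=\overline{a(x,-\xi)}$, so that $\overline{\Op(a)v}=\Op(\check a)\bar v$. Let $\partial_tv=A^\sharp v+f'$ and $w=v+\Op(\mathsf s)\bar v$, with $\mathsf s\in\cD^{-1}$. Then
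\begin{equation}\label{diag}
\partial_tw=\Op(\ell)w+\Op(\mathsf r)\bar v+f'+\Op(\mathsf s)\bar f',
\end{equation}
where
\[
\ell=\ell_1+\mathsf s\#\check{\tilde\ell},\qquad\mathsf r=\tilde\ell+\partial_t\mathsf s+\mathsf s\#\check\ell_1-\ell\#\mathsf s.
\]
For $\mathsf s=0$ we have $\mathsf r\in\cD^1$. Suppose that $\mathsf r\in\cD^m$ with $m\le1$. Subtract $\mathsf r/(2i(p^\sharp+C))$ from $\mathsf s$, where $C$ is so large that $p^\sharp+C\ge c\la\xi\ra^2$. Since $\ell_1+ip^\sharp$ and $\check\ell_1-ip^\sharp$ belong to $\cD^1$, the new remainder lies in $\cD^{m-1/2}$. Each correction uses one more time derivative. After $2\sigma+2<r$ corrections we have $\mathsf r\in\cD^{-\sigma}$, and $\ell$ is as in \eqref{red}.

\smallskip\noindent{\bf Step 2.}
Let $w$ solve \eqref{red}, and put $V=\cE w$. Take $\chi,\chi_1\in C_0^\infty(\{|x|<R\})$ real, with $\chi=1$ for $|x|\le R/2$ and $\chi_1=1$ near the support of $\chi$. Let $\ell_2$ be given by Lemma \ref{weight}(c), with $N$ large. If $Q=\la D\ra^{1/2}\la x\ra^{-\kappa/2}$, then $(Q^*)^{-1}\Op(\ell_2)Q^{-1}$ is bounded on $L^2$. Hence
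\[
|\la\Op(\ell_2)V,V\ra|\le C_1\la\Op(\la x\ra^{-\kappa}\la\xi\ra)V,V\ra+C\|V\|_0^2.
\]
By \eqref{mono} and \eqref{sharp}, for $|x|\ge R/2$ and $|\xi|\ge1$,
\[
H_{p^\sharp}\Lambda\le(C-\nu\log|\xi|)\la x\ra^{-\kappa}|\xi|.
\]
So, for $C_2$ large, the scalar symbol
\[
-H_{p^\sharp}\Lambda-C_1\la x\ra^{-\kappa}\la\xi\ra+C_2\chi^2\la\xi\ra^{3/2}+C_2\in S^{3/2}
\]
is non-negative. The operator $\Op(p^\sharp)$ is symmetric. The Fefferman--Phong inequality (Theorem \ref{FP}) and Lemma \ref{weight} thus give
\[
\tfrac12\tfrac d{dt}\|V\|_0^2\le C_2\la\Op(\chi^2\la\xi\ra^{3/2})\cE w,\cE w\ra+C\cN^2+C\cN\|f\|_{s_+}.
\]
On $|x|\le R$ the symbol $e^\Lambda$ has order at most $s+\nu$. The first term on the right is therefore at most $C\|\chi_1w\|^2_{s+\nu+1}+C\cN^2$. Also $\|\partial_tw\|_{s_-}\le C\cN+\|f\|_{s_+}$, by Lemma \ref{weight}(a). We conclude that
\begin{equation}\label{ext}
\tfrac d{dt}\cN^2\le C\cN^2+C\|\chi_1w\|_{s+\nu+1}^2+C\cN\|f\|_{s_+}.
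\end{equation}

\smallskip\noindent{\bf Step 3.}
We now prove that
\begin{equation}\label{int}
\|\chi_1w(t)\|_{s+\nu+1}\le C\cM(t).
\end{equation}
Apply Lemma \ref{contr} with $\eps_*$ defined by $C_n\eps_*\int\la\zeta\ra^{-2n-1}d\zeta=1/2$. If $K=\emptyset$, take $\cU=\emptyset$, $\tau_*=1$ and $[\,\cdot\,]=0$. For $\tau_1>0$ and $0<\eps_1<1/8$ set
\begin{align*}
\cK_1&=\{|x|\le R,\ |p_0-1|\le4\eps_1\},\\
\cV&=\{z:\ \Psi^\tau z\in\cK_1\text{ for }|\tau|\le\tau_1\},\\
\cV^\circ&=\{z:\ |x(\Psi^\tau z)|<R\text{ for }|\tau|\le\tau_1\}.
\end{align*}
The compact sets $\cV$ decrease to $K$ as $\tau_1\to+\infty$ and $\eps_1\to0$. We fix these parameters so that $\cV\subset\cU$.

Suppose that $z\in\cK_1$ is not incoming. The convexity in \eqref{mono} then forces $|x(\Psi^\tau z)|<R$ for all $\tau>0$. Consequently every point of the compact set
\[
Y=\Psi^{\tau_*}(\cV)\cup\Psi^{\tau_1+1}(\cK_1)
\]
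is incoming or lies in the open set $\cV^\circ$. By Lemma \ref{esc} there is a compact set $\cO$ of incoming points such that $\cV^\circ\cup\cO$ is a neighbourhood of $Y$. By Lemmas \ref{esc} and \ref{packet}(a),
\begin{equation}\label{inc}
W(t',z)\le Ch^\mu\cM(t)\qquad\text{for }z\in\cO,\ t'\le t.
\end{equation}
We shall use Lemma \ref{packet} on $K_\eps\cup\cK_1$, with $\tau=\tau_*$ and $\tau=\tau_1+1$. We fix $\eta$ so small that, for small $h$, the corresponding maps $\Psi_\zeta$ send $\cV$ and $\cK_1$, respectively, into $\cV^\circ\cup\cO$. We also require that Lemma \ref{contr} applies to the first of these families. All these choices are independent of $s$.

Fix $t$. Let $j_0$ be the least integer with $2^{-j_0}\le h^{\mu+|s_-|}$, so that $j_0=O(\log(1/h))$. For $j\le j_0+1$ put
\[
t_j=t-h(\tau_1+1)-jh\tau_*,\qquad\cV_j=\cV^\circ\cap\{|p(t,\cdot)-1|\le2\eps_1+(j+1)h^{1/5}\}.
\]
For small $\eta$ and $h$ we have $\cV_j\subset\cV$. Since $t-t_j=O(h\log(1/h))$, the maps $\Psi_\zeta$ of the step from $t_j$ to $t_{j+1}$ change $p(t,\cdot)$ by $O(h^{1/4})$. They therefore send $\cV_j$ into $\cV_{j+1}\cup\cO$.

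Let $N_j=[1_{\cV_j}W(t_j,\cdot)]$ when $t_j\ge0$. Plaques have bounded measure. So Lemma \ref{packet}(b), Lemma \ref{contr} and \eqref{inc} yield
\[
N_j\le\tfrac12N_{j+1}+Ch^\mu\cM(t)\qquad\text{if }t_{j+1}\ge0.
\]
We iterate until $t_j<h\tau_*$ or $j=j_0$. In the first case $N_j\le Ch^\mu\cM(t)$, by Lemma \ref{packet}(a). In the second case $2^{-j}N_j\le Ch^\mu\cM(t)$, by \eqref{crude}. Hence $N_0\le Ch^\mu\cM(t)$.

Now let $z$ belong to $\cK_0=\{|x|\le R,\ |p_0-1|\le\eps_1\}$. If $t_0\ge0$, apply Lemma \ref{packet}(b) with $\tau=\tau_1+1$. The points $\Psi_\zeta z$ lie in $\cV_0\cup\cO$, and the affine map $\zeta\mapsto\Psi_\zeta z$ has Jacobian at least $h^n$. By \eqref{fub} and \eqref{inc},
\begin{equation}\label{point}
W(t,z)\le Ch^{-n}N_0+Ch^\mu\cM(t)\le Ch^{\mu-n}\cM(t),\qquad z\in\cK_0,\ h\le h_0.
\end{equation}
If $t_0<0$, the final bound follows directly from Lemma \ref{packet}(a).

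Choose $\beta\in C_0^\infty((1-\eps_1,1+\eps_1))$ with $\int_0^\infty\beta(h^2)\,dh/h=1$, and let $a=\chi_1\beta(p_0)$. Then $\chi_1$ differs from $\int_0^{h_0}\Op_h(a)\,dh/h$ by an operator with compactly supported symbol. Expand $w(t)$ in wave packets by \eqref{resol}. For $z\in\cK_0$ we use \eqref{point} and $\|\Op_h(a)\phi_z\|_k\le Ch^{-k}$. For $z\notin\cK_0$ we use \eqref{crude} and $\|\Op_h(a)\phi_z\|_k=O((h/\la z\ra)^\infty)$. With $k=s+\nu+1=\mu-2n-1$, this gives
\[
\|\Op_h(a)w(t)\|_k\le Ch^{-n}h^{\mu-n}h^{-k}\cM(t)=Ch\,\cM(t).
\]
Integration in $h$ proves \eqref{int}.

\smallskip\noindent{\bf Step 4.}
Insert \eqref{int} in \eqref{ext} and integrate. We get
\[
\cM(t)^2\le C\Big(\|w(0)\|_{s_+}+\int_0^t\|f\|_{s_+}\Big)^2+C\int_0^t\cM^2.
\]
We apply Gronwall's inequality and Lemma \ref{weight}(a), and rename $s_-+2$ as $s$. Thus, for all real $s$,
\[
\|w(t)\|_s\le C\Big(\|w(0)\|_{s+\sigma}+\int_0^t\|f\|_{s+\sigma}\Big).
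\]
We use this for \eqref{diag}, where $\|\Op(\mathsf r)\bar v\|_{s+\sigma}\le C\|v\|_s$. By interpolation $\|v\|_s\le2\|w\|_s+C\|v\|_{s-2}$, and the equation gives $\|\partial_tv\|_{s-2}\le C\|v\|_s+\|f'\|_s$. Another application of Gronwall's inequality yields
\begin{equation}\label{apr}
\|v(t)\|_s\le C\Big(\|v(0)\|_{s+\sigma}+\int_0^t\|f'\|_{s+\sigma}\Big),\qquad s\in\R.
\end{equation}
For a solution of $Lv=f$ we have $f'=-if+(A-A^\sharp)v$.

Let $s\ge2$ be an integer and $k=s+\sigma$. The function $(A-A^\sharp)v$ is a sum of terms $(a-a_j)\partial^\alpha\psi_j(D)v$ with $|\alpha|\le2$, and of similar terms in $\bar v$. Write $a-a_j=a_j'+a_j''$, where $a_j'=\vartheta(2^{-j}D)(a-a_j)$. Then
\[
\|a_j'\|_{L^\infty}\le C2^{-j(\sigma+3)},\qquad\|\partial^\beta a_j''\|_{L^\infty}\le C2^{-j(k+1-|\beta|)}|L|_{k+2}\quad\text{for }|\beta|\le k.
\]
The term containing $a_j'$ has spectrum in $|\xi|\le C2^j$, so its $H^k$ norm is at most $C2^{-j}\|v\|_s$. By Leibniz's rule, the term containing $a_j''$ has $H^k$ norm at most $C2^{-j}|L|_{k+2}\|v\|_2$. Hence
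\[
\|(A-A^\sharp)v\|_{s+\sigma}\le C\|v\|_s+C|L|_{s+\sigma+2}\|v\|_2.
\]
We insert this in \eqref{apr} and use Gronwall's inequality, first for $s=2$ and then for any $s$. This proves \eqref{tame}, and uniqueness.

Moreover, $A-A^\sharp$ has order $-\infty$, because the coefficients are smooth in $x$. So \eqref{apr} also holds with $f$ in place of $f'$ for every real $s$, with constants that now depend on $L$.

\smallskip\noindent{\bf Step 5.}
Consider the adjoint of $L$ for the real scalar product. After complex conjugation and the substitution $t\mapsto T-t$, it becomes an operator $L'$ of the form \eqref{L}. Its metric is $g(T-t)$, its first order coefficient is $-b^T(T-t)$, and $|L'|_{r+1}\le C|L|_{r+2}$.

The isometry $\iota(x,\xi)=(x,-\xi)$ conjugates $\Phi$ to $\Psi$ and exchanges $E^u$ with $E^s$. The amplification matrix of $-b_0^T$ at $\iota z$ is $\cA^-_\tau(z)^T$. By \eqref{sym}, the pairs $(g_0,-b_0^T)$ and $(g_0,b_0)$ have the same pressure. Hence, for $\eta$ small, the last statement of Step 4 applies to $L'$.

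Use it with negative indices. The Hahn--Banach theorem gives, for every $s$, a weak solution $v\in L^\infty(0,T;H^s)$ of $Lv=f$, $v(0)=v_0$. By the equation, $v\in C^1([0,T];H^{s-4})$. For large $s$ the a priori estimate extends to this class by density. So $v$ does not depend on $s$, and $v\in C^1([0,T];H^\infty)$.
\end{proof}

\section{The quasilinear problem}\label{sec3}

We work with the real Fr\'echet spaces
\[
X=C^{r+1}([0,T];\cH),\qquad Y=C^r([0,T];\cH)\times\cH.
\]
They are graded by the number of space derivatives, and they are tame (Appendix \ref{appA}). Define $\cF:X\to Y$ by
\[
\cF(u)=\big(i\partial_tu+g^{jk}(u,\nabla u)\partial_j\partial_ku-F(u,\nabla u),\ u(0)\big).
\]
By the Moser estimates for products and compositions, $\cF$ is smooth tame. Its derivative is $D\cF(u)v=(L_uv,v(0))$, with $L_u$ of the form \eqref{L}.

Since $g(0)=I$ and $dF(0)=0$, the coefficients of $L_u$ entering $|L_u|_k$ vanish at $u=0$. By Sobolev's inequality, locally in $u$,
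\begin{equation}\label{moser}
|L_u|_k\le C_k(1+\|u\|_{X,k+n+3}).
\end{equation}
Given $C_*$, let $\eta$ be as in Theorem \ref{lin}. Let $\Omega\subset X$ be the open set of those $u$ for which $L_u$ satisfies \eqref{adm}.

\begin{Lemma}\label{inv}
For $u\in\Omega$ the map $D\cF(u):X\to Y$ is bijective. The family of inverses $S:\Omega\times Y\to X$ is smooth tame.
\end{Lemma}

\begin{proof}
Given $(f,v_0)\in Y$, let $v$ be the solution provided by Theorem \ref{lin}. For $0<\epsilon\le1$ put $\omega=\la x\ra/\la\epsilon x\ra$. Then
\[
L_u(\omega^\alpha v)=\omega^\alpha f+[L_u,\omega^\alpha]v.
\]
The commutator has order one. Its coefficients are products of coefficients of $L_u$ with derivatives of $\omega^\alpha$ of positive order, and the latter are $O(\omega^{\alpha-1})$ uniformly in $\epsilon$. We apply \eqref{tame} to $v$, then to $\omega^{\kappa-1}v$, then to $\omega^\kappa v$, and let $\epsilon\to0$. By \eqref{moser} we obtain a tame estimate for $\la x\ra^\kappa v$ in terms of $(u,f,v_0)$.

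The equation expresses the first $r+1$ time derivatives of $v$, at the cost of at most $2r+2$ further space derivatives. Hence $v\in X$, and $S$ satisfies tame estimates. These estimates and the identity
\[
S(u)-S(u')=S(u)\big(D\cF(u')-D\cF(u)\big)S(u')
\]
show that $S$ is continuous. Theorem \ref{NM}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As in \cite{AB}, we flatten the error of an approximate solution near $t=0$. The equation determines recursively $u_1,\dots,u_{r+1}\in\cH$ such that the function $u^a=\sum_{j=0}^{r+1}t^ju_j/j!$ satisfies
\[
\cF(u^a)=(f^a,u_0),\qquad\partial_t^jf^a(0)=0\quad\text{for }j\le r.
\]
Take $C_*$ larger than $|L_{u^a}|_{r+2}$, computed on $[0,1]$. This fixes $\eta$. At $t=0$ the coefficients $g,b$ of $L_{u^a}$ are $g_0,b_0$, so $u^a\in\Omega$ if $T$ is small. By Lemma \ref{inv} and Theorem \ref{NM}(b), $\cF$ has a smooth tame inverse on a neighbourhood of $(f^a,u_0)$, with values in $\Omega$.

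Let $\rho$ be smooth, with $\rho(t)=0$ for $t\le1$ and $\rho(t)=1$ for $t\ge2$. We have $\partial_t^jf^a=o(t^{r-j})$ in $\cH$ for $j\le r$. Hence $f^\epsilon=\rho(t/\epsilon)f^a$ tends to $f^a$ in $C^r([0,T];\cH)$. Fix $\epsilon$ small. For every $u_0'$ near $u_0$, the function $u=\cF^{-1}(f^\epsilon,u_0')$ is defined and solves \eqref{CP} on $[0,T^*]$, where $T^*=\epsilon$. It is a smooth tame function of $u_0'$.

Let $u'$ be another solution with the same datum. By the equation, both solutions are smooth in $t$ with values in $\cH$ on $[0,T^*]$. Suppose that they agree on $[0,t_0]$, with $t_0<T^*$. Then all their time derivatives agree at $t_0$. The difference satisfies
\[
L(u'-u)=0,\qquad L=\int_0^1L_{u+\theta(u'-u)}\,d\theta.
\]
At $t_0$, the coefficients of $L$ and their derivatives coincide with those of $L_u$. So \eqref{adm} holds for $L$ on a short interval starting at $t_0$, and Theorem \ref{lin} gives $u'=u$ there. Uniqueness on $[0,T^*]$ follows.
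\end{proof}

\section{Further results}\label{sec4}

We first exhibit trapping data to which Theorem \ref{main} applies, with no restriction on $F$. The symbolic dynamics of widely spaced scatterers is classical; see \cite{KK} for potentials.

Let $\phi^1,\dots,\phi^N\in C_0^\infty(\{|x|<R_0\};\C^d)$, and suppose that each metric $g(\phi^j,\nabla\phi^j)$ is positive definite and non-trapping. Consider the geodesic of the $j$-th metric that arrives along the line $\rho+\R\omega$, where $\omega\in S^{n-1}$ and $\rho\perp\omega$. Denote its outgoing direction by $\Omega_j(\omega,\rho)$.

For distinct points $y_1,\dots,y_N$ put $\omega_{ij}=(y_j-y_i)/|y_j-y_i|$. We call the configuration \emph{regular} if no three points are collinear and $\omega_{jk}$ is a regular value of $\Omega_j(\omega_{ij},\cdot)$ whenever $i\ne j$ and $j\neq k$. If no bump reverses the direction of a ray, then almost every configuration is regular, by the theorems of Sard and Fubini.

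\begin{Th}\label{bumps}
For a regular configuration and all sufficiently large $\lambda$, the datum
\[
u_0(x)=\sum_j\phi^j(x-\lambda y_j)
\]
satisfies the hypotheses of Theorem \ref{main}. The flow on $K$ is a suspension of a subshift of finite type.
\end{Th}

\begin{proof}
Call a \emph{passage} any $(i,j,k,\rho)$ with $\Omega_j(\omega_{ij},\rho)=\omega_{jk}$. Since $\omega_{jk}\ne\omega_{ij}$, we have $|\rho|\le R_0$. By regularity, the number $Q$ of passages is finite. Let $(\omega,\omega')$ be near $(\omega_{ij},\omega_{jk})$. By the implicit function theorem, the geodesics of the $j$-th bump with incoming direction $\omega$ and outgoing direction $\omega'$ correspond bijectively to the passages $(i,j,k,\cdot)$. Their incoming and outgoing impact vectors $\rho^\mp(\omega,\omega')$ are smooth.

A trapped geodesic visits a sequence of balls $B(\lambda y_{j_l},R_0)$, $l\in\mathbb Z$, with $j_{l+1}\ne j_l$. Between them it has directions $\omega_l=\omega_{j_lj_{l+1}}+O(1/\lambda)$. It thus determines a sequence of passages with matching indices. Conversely, such a sequence is realized exactly when each $\omega_l$ is the unit vector in the direction of
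\[
\lambda(y_{j_{l+1}}-y_{j_l})+\rho^-_{l+1}(\omega_l,\omega_{l+1})-\rho_l^+(\omega_{l-1},\omega_l).
\]
This is a fixed point equation in $\ell^\infty(\mathbb Z)$ with Lipschitz constant $O(1/\lambda)$, so it has a unique solution. The return map on $K$ is therefore conjugate to a subshift of finite type, of entropy at most $\log Q$.

Let $(J,J')$ be a normal Jacobi field at the entrance of a ball. Crossing the ball acts on it by a bounded matrix. The block that maps $J$ to the outgoing $J'$ is $\partial_\rho\Omega_j$, which is uniformly invertible. The subsequent free flight acts by $(J,J')\mapsto(J+\Delta J',J')$, with $\Delta$ comparable to $\lambda$. For a small fixed $c_0$, the cone $|J'|\le c_0|J|$ is thus mapped into $|J'|\le C|J|/\lambda$, and $|J|$ is multiplied by at least $c\lambda$. The same is true for the reversed flow. By the cone criterion \cite{FH}, $K$ is hyperbolic, with unstable Jacobian at least $(c\lambda)^{n-1}$ per return.

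The coefficient $b_0$ is supported in the balls. So $\int\|b_0\cdot\xi\|\,d\tau\le C_0$ on each return, with $C_0$ independent of $\lambda$. Now $\cP$ is at most the usual pressure of the continuous function $\|b_0\cdot\xi\|-\frac12\partial_\tau\log J_\tau|_{\tau=0}$. Return times are at most $C\lambda$. The variational principle and Abramov's formula \cite{FH} give, for large $\lambda$,
\[
\cP\le\frac{\log Q+C_0-\frac{n-1}2\log(c\lambda)}{C\lambda}<0.\qedhere
\]
\end{proof}

\begin{Ex}\label{ex}
Consider the scalar equation
\[
i\partial_tu+(1+|u|^2)\Delta u=u\,\partial_{x_1}u.
\]
Take $\phi^j=\pm\phi$, where $0\ne\phi\in C_0^\infty$ is non-negative, radial, radially non-increasing and small in $C^1$. The metric of one bump is non-trapping. Along its geodesics $x\wedge\xi$ is conserved and $\dot\xi=-|\xi|^2\nabla(\phi^2)$ points outwards, so the direction turns monotonically. The deflection angle vanishes for $\rho=0$ and for $|\rho|\ge R_0$, and it has a maximum $\alpha_0\in(0,\pi/2)$. Every angle in $(0,\alpha_0)$ is attained at least twice.

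Choose a regular configuration close to the vertices of a regular $N$-gon, with $2\pi/N<\alpha_0$. At each vertex there are at least two passages from one side to the next. Hence $K$ has positive entropy.

Here $b_0=-\nabla|u_0|^2-u_0e_1$, and the gradient contributes nothing over a closed geodesic. Over one period, therefore,
\[
\log|\cA_\tau|=\sum_j\pm\int\phi(x-\lambda y_j)\,\xi_1\,d\tau.
\]
Take a closed geodesic that goes round the polygon. After rotating the configuration, we may assume that $\xi_1>0$ at one vertex. The signs can then be chosen so that the sum is not zero. Ichinose's condition fails for this datum, and Theorem \ref{main} applies nevertheless.
\end{Ex}

Finally we show that the loss of derivatives is real. The same computation shows that Theorem \ref{lin} is false without a restriction on the amplification, since $\sigma$ depends only on $n$.

\begin{Prop}\label{loss}
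Let $d=1$, and suppose that $\int\Re b_0\cdot\xi\,d\tau\neq0$ over a closed geodesic of $g_0$. For $\lambda\in\R$ put $L=i\partial_t+\partial_jg_0^{jk}\partial_k+\lambda b_0\cdot\nabla$. There is $c>0$, independent of $\lambda$, such that an estimate
\[
\|v(t)\|_0\le C\Big(\|v(0)\|_{\sigma'}+\int_0^t\|Lv\|_{\sigma'}\Big),\qquad v\in C^1([0,T];H^\infty),
\]
can hold only if $\sigma'\ge c|\lambda|$.
\end{Prop}

\begin{proof}
Orient the geodesic so that $-\lambda\int\Re b_0\cdot\xi\,d\tau\ge0$, and let $z$ be one of its points. Cut off the symbol near the geodesic, as in Lemma \ref{packet}, and solve forward in time with datum $\phi_z$. Write the solution as $v(h\varsigma)=e^{i\alpha}\cT_{\Phi^\varsigma z}\varphi(\varsigma)$.

Let $m_k$ be the maximum of $\|Z_1\cdots Z_j\varphi\|_0$ over $j\le k$. Commuting $k$ operators $Z$ with the generator produces $k$ terms of the type \eqref{comm}, and terms bounded by $C_km_{k-1}$. Hence
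\[
m_k\le C_{k,\lambda}e^{C_1(k+1+|\lambda|)\varsigma},\qquad m_0\ge e^{-C_1(1+|\lambda|)\varsigma},
\]
with $C_1$ independent of $k$ and $\lambda$.

Let $\varsigma\le(4C_1)^{-1}\log(1/h)$. Then $m_k\le C_{k,\lambda}h^{-(k+1+|\lambda|)/4}$ for all $k$, so the cut-off causes an error $Lv=O(h^\infty)$. The interpolation inequality $m_1\le C_km_0^{1-1/k}m_k^{1/k}$, with $k$ large, gives $m_1\le Ch^{-1/3}m_0$. Therefore
\[
\partial_\varsigma\log m_0=-\lambda\Re(b_0\cdot\xi)(\Phi^\varsigma z)+O(h^{1/2}m_1/m_0)=-\lambda\Re(b_0\cdot\xi)(\Phi^\varsigma z)+O(h^{1/6}).
\]
At the final time, $\|v\|_0\ge c'h^{-c|\lambda|}$. Since $\|v(0)\|_{\sigma'}\le Ch^{-\sigma'}$, the claim follows as $h\to0$.
\end{proof}

\appendix

\section{The Nash--Moser theorem}\label{appA}

We use Hamilton's terminology \cite{Ha}. A map $P$ between graded Fr\'echet spaces is \emph{tame} if it is continuous and each point has a neighbourhood on which
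\[
\|P(u)\|_k\le C_k(1+\|u\|_{k+k_0})
\]
for all large $k$, with $k_0$ fixed. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. A graded space is \emph{tame} if it is a tame direct summand of a space of exponentially decreasing sequences in a Banach space.

The spaces $\cH$ and $C^l([0,T];\cH)$ are tame. To see this, map $u$ to the sequence of pieces of $\la x\ra^\kappa u$ in a Littlewood--Paley decomposition with ratio $e$. These pieces lie in $L^2$ or $C^l([0,T];L^2)$, respectively. Summation against slightly wider multipliers gives a tame left inverse.

\begin{Th}[{\cite[II.3.1.1 and III.1.1.1]{Ha}}]\label{NM}
Let $X,Y$ be tame spaces, $\Omega\subset X$ open, and $\cF:\Omega\to Y$ smooth tame. Suppose that $D\cF(u)$ is bijective for all $u\in\Omega$, and let $S:\Omega\times Y\to X$ be the family of inverses.

{\rm(a)} If $S$ is tame, then it is smooth tame.

{\rm(b)} If $S$ is smooth tame, then $\cF$ is locally invertible and its local inverses are smooth tame.
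\end{Th}

\section{Weyl calculus and wave packets}\label{appB}

We denote the Weyl quantization by $\Op$, and set $\Op_h(a)=\Op(a(x,h\xi))$. With $\delta=1/10$, the class $S^m$ is defined by
\[
|\partial_\xi^\alpha\partial_x^\beta a|\le C_{\alpha\beta}\la\xi\ra^{m-|\alpha|+\delta|\beta|},
\]
and $\cD^m=\la x\ra^{-\kappa}S^m$. The operator $\Op(a)\Op(a')$ has symbol
\[
a\#a'\sim aa'+\tfrac1{2i}H_aa'+\cdots,\qquad H_a=\partial_\xi a\cdot\partial_x-\partial_xa\cdot\partial_\xi.
\]
Each term of the expansion gains $1-\delta$ in the order, and the weights in $x$ multiply. A change of quantization has an expansion of the same kind. Operators with symbol in $S^m$ map $H^{s+m}$ to $H^s$. Symbols in $C_b^\infty$ give bounded operators on $L^2$. All bounds depend on finitely many seminorms; see \cite[\S\S18.5--18.6]{Ho}.

\begin{Th}[{Fefferman--Phong, \cite[Theorem 18.6.8]{Ho}}]\label{FP}
If $a\in S^{2(1-\delta)}$ is scalar and non-negative, then $\la\Op(a)V,V\ra\ge-C\|V\|_0^2$. The constant depends on finitely many seminorms of $a$.
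\end{Th}

For the following facts see \cite{CR}. Let $\varphi_0(y)=\pi^{-n/4}e^{-|y|^2/2}$. For $z=(x,\xi)$ define the unitary operator
\[
\cT_z\varphi(y)=h^{-n/4}e^{i(y-x/2)\cdot\xi/h}\varphi\big((y-x)/\sqrt h\big).
\]
Put $\phi_z=\cT_z\varphi_0$, and let $\varphi_\zeta$ be the function $\phi_\zeta$ for $h=1$. Then $\cT_z^{-1}\Op_h(a)\cT_z=\Op(a(z+\sqrt h\,\cdot))$, and $\cT_z\varphi_\zeta$ equals $\phi_{z+\sqrt h\zeta}$ up to a factor of modulus one. Moreover
\begin{equation}\label{resol}
w=(2\pi h)^{-n}\int\la w,\phi_z\ra\phi_z\,dz,
\end{equation}
componentwise, and in particular for $h=1$.

Suppose that $\varphi^0$ is the evolution of $\varphi_0$ under a real quadratic Hamiltonian with classical flow $M$. Its Wigner function is $\pi^{-n}e^{-|M^{-1}\zeta|^2}$. With $\Sigma=(I+MM^T)^{1/2}$, Moyal's identity gives
\begin{equation}\label{gauss}
|\la\varphi^0,\varphi_{\Sigma\zeta}\ra|=2^{n/2}(\det\Sigma)^{-1/2}e^{-|\zeta|^2/2}.
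\end{equation}

\begin{thebibliography}{99}
\bibitem{An} N. Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008).
\bibitem{AB} A. Ascanelli, C. Boiti, \emph{Semilinear $p$-evolution equations in Sobolev spaces}, arXiv:1508.00020.
\bibitem{Ch} H. Chihara, \emph{Local existence for semilinear Schr\"odinger equations}, Math. Japon. 42 (1995).
\bibitem{Chr} H. Christianson, \emph{Cutoff resolvent estimates and the semilinear Schr\"odinger equation}, arXiv:0706.4315.
\bibitem{CR} M. Combescure, D. Robert, \emph{Coherent States and Applications in Mathematical Physics}, Springer, 2012.
\bibitem{Co} C. Conley, \emph{Isolated Invariant Sets and the Morse Index}, Amer. Math. Soc., 1978.
\bibitem{DV} K. Datchev, A. Vasy, \emph{Gluing semiclassical resolvent estimates via propagation of singularities}, arXiv:1008.3964.
\bibitem{DL} M. Demers, C. Liverani, \emph{Stability of statistical properties in two-dimensional piecewise hyperbolic maps}, Trans. Amer. Math. Soc. 360 (2008).
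\bibitem{Do} S. Doi, \emph{Remarks on the Cauchy problem for Schr\"odinger-type equations}, Comm. Partial Differential Equations 21 (1996).
\bibitem{FT} F. Faure, M. Tsujii, \emph{The semiclassical zeta function for geodesic flows on negatively curved manifolds}, Invent. Math. 208 (2017).
\bibitem{FI} R. Feola, F. Iandoli, \emph{Local well-posedness for the quasi-linear Hamiltonian Schr\"odinger equation on tori}, J. Math. Pures Appl. 157 (2022).
\bibitem{FH} T. Fisher, B. Hasselblatt, \emph{Hyperbolic Flows}, European Mathematical Society, 2019.
\bibitem{Ha} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).
\bibitem{HV} P. Hintz, A. Vasy, \emph{Global analysis of quasilinear wave equations on asymptotically Kerr--de Sitter spaces}, Int. Math. Res. Not. (2016).
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
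\bibitem{Ic} W. Ichinose, \emph{The Cauchy problem for Schr\"odinger type equations with variable coefficients}, Osaka J. Math. 24 (1987), 853--886.
\bibitem{Ik} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988).
\bibitem{KB} K. Kajitani, A. Baba, \emph{The Cauchy problem for Schr\"odinger type equations}, Bull. Sci. Math. 119 (1995).
\bibitem{KPRV} C. Kenig, G. Ponce, C. Rolvung, L. Vega, \emph{The general quasilinear ultrahyperbolic Schr\"odinger equation}, Adv. Math. 206 (2006).
\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, \emph{The Cauchy problem for quasi-linear Schr\"odinger equations}, Invent. Math. 158 (2004).
\bibitem{KK} A. Knauf, M. Krapf, \emph{The non-trapping degree of scattering}, Nonlinearity 21 (2008).
\bibitem{MMT} J. Marzuola, J. Metcalfe, D. Tataru, \emph{Quasilinear Schr\"odinger equations III: large data and short time}, Arch. Ration. Mech. Anal. 242 (2021).
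\bibitem{NZ} S. Nonnenmacher, M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009).
\bibitem{PT} B. Pineau, M. A. Taylor, \emph{Low regularity solutions for the general quasilinear ultrahyperbolic Schr\"odinger equation}, arXiv:2310.19221.
\bibitem{Po} M. Poppenberg, \emph{On the local well posedness of quasilinear Schr\"odinger equations in arbitrary space dimension}, J. Differential Equations 172 (2001).
\bibitem{Sc} E. Schenck, \emph{Energy decay for the damped wave equation under a pressure condition}, Comm. Math. Phys. 300 (2010).
\bibitem{Ta} M. E. Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Birkh\"auser, 1991.
\end{thebibliography}

\end{document}
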